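\documentclass[12pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\D}{\mathbb D}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\operatorname{id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Thin Grauert Tubes over Anosov Manifolds are Covered by Lempert Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N$ be a closed real-analytic Riemannian manifold with Anosov geodesic
flow, for instance one of negative curvature. We prove that every
sufficiently thin Grauert tube over the universal cover of $N$ is
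biholomorphic to a bounded Lempert domain with unique complex geodesics.
Conversely, the Lempert property of thin tubes excludes conjugate points, and
it persists under perturbations of the metric exactly when the metric is
Anosov. As an application we obtain, in every dimension $n\ge3$, a bounded
Lempert domain with a Kobayashi ball which is not a Lempert domain. This
answers a question of Nikolov and Zwonek.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Lempert domains and convexity}
On a complex manifold $D$ the Carath\'eodory distance, the Kobayashi distance
and the Lempert function satisfy $c_D\le k_D\le\ell_D$; see \cite{JP}. Our
normalization is $k_\D(0,t)=\operatorname{artanh}t$. A \emph{complex
geodesic} is a holomorphic map $\phi:\D\to D$ with a holomorphic left inverse
$F:D\to\D$. A taut manifold is \emph{Lempert} if $c_D=\ell_D$, or
equivalently if any two points lie on a complex geodesic.

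Bounded convex domains and strongly linearly convex domains have this
property by Lempert's theorem \cite{L81,L84}. The symmetrized bidisc
\cite{AY} and the tetrablock \cite{EKZ} were first treated by special
methods. Pflug and Zwonek \cite{PZ12} and Edigarian \cite{Ed2} later showed
that these two domains, as well as the pentablock and the hexablock, are
increasing unions of strongly linearly convex domains. The same holds for
bounded $\C$-convex domains of class $C^{1,\alpha}$, $\alpha>1/2$ \cite{Ed1}.
In all these cases the equality $c_D=\ell_D$ thus comes from a form of
convexity.

Nikolov and Zwonek \cite{NZ} proved that the Kobayashi balls of such unions
are again Lempert domains, and asked whether this is true in every Lempert
domain. We prove a Lempert theorem whose hypothesis is dynamical, and use it
to answer their question.

\subsection{Grauert tubes}
Throughout, $(N,g)$ is a closed connected real-analytic Riemannian manifold
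of dimension $n\ge2$, and $X$ is its universal cover, with distance $d$. By
Guillemin--Stenzel \cite{GS} and Lempert--Sz\H oke \cite{LS}, for small $r$
the \emph{Grauert tube}
\[
 X_r=\{v\in TX:|v|<r\}
\]
has a unique complex structure in which
$\gamma(u+iv):=v\dot\gamma(u)$, $|v|<r$, is holomorphic for every unit speed
geodesic $\gamma$. It is a complexification of the zero section $X$, and
$\rho(v)=|v|^2$ is real-analytic and strictly plurisubharmonic. The tube
covers a strongly pseudoconvex domain in a Stein manifold, so it is taut. If
$g$ is flat, $X_r$ is the convex tube over a ball.

The metric $g$ is called \emph{Anosov} if its geodesic flow is an Anosov
flow. Negatively curved metrics are Anosov. An Anosov metric may also have
positive curvature somewhere, and its balls in $X$ need not be convex
\cite{Gu}.

\subsection{Main results}

\begin{theorem}\label{thm:main}
\textup{(a)} If $g$ is Anosov, then for all sufficiently small $r$ the tube
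$X_r$ is biholomorphic to a bounded Lempert domain in $\C^n$. Any two
distinct points, and any nonzero tangent vector, determine a complex geodesic
which is unique up to parametrization. On $X$ one has
$c_{X_r}=\frac{\pi}{4r}\,d$.

\textup{(b)} If $X_r$ is Lempert for arbitrarily small $r$, then $g$ has no
conjugate points.
\end{theorem}

\begin{corollary}\label{cor:stable}
The metric $g$ is Anosov if and only if, for every real-analytic metric in
some $C^2$ neighborhood of $g$, all sufficiently thin Grauert tubes over $X$
are Lempert.
\end{corollary}

\begin{theorem}\label{thm:ball}
For every $n\ge3$ there is a bounded Lempert domain in $\C^n$ with a
Kobayashi ball $B$ such that $c_B\ne\ell_B$.
\end{theorem}

The equality $c=\ell$ passes to increasing unions. By the result of
\cite{NZ}, the tube used for Theorem~\ref{thm:ball} therefore has no
exhaustion by domains biholomorphic to strongly linearly convex ones. Hence
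Theorem~\ref{thm:main} cannot be obtained by the method of \cite{PZ12,Ed2}.
We do not know whether the absence of conjugate points alone makes thin tubes
Lempert.

After a dilation, $X_r$ is locally close to the flat tube. However, the flat
tube is not strongly convex and its geodesics are arbitrarily long, so the
usual stability theory does not apply. We use a complexified Busemann
function as a coordinate along a geodesic $\gamma$. The defect of convexity
is then proportional to the distance from $\gamma$. Long stationary discs
approach $\gamma$ exponentially fast, and this allows the defect to be
corrected.

Stationary discs, and the construction of left inverses by the argument
principle, are due to Lempert \cite{L81}. Our discs solve an equation of
Bishop type \cite{Bi}. The geodesics of flat tubes were described by
Zaj\k ac \cite{Za}; see also \cite{PZ18}.

Sections~\ref{sec:cal}--\ref{sec:passage} contain the proof of
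Theorem~\ref{thm:main}(a). Part (b) and Corollary~\ref{cor:stable} are proved
in Section~\ref{sec:converse}, and Theorem~\ref{thm:ball} in
Section~\ref{sec:ball}.

\section{Calibrations and the bounded realization}\label{sec:cal}

We write $a\cdot b=\sum a_jb_j$. A constant is \emph{uniform} if it is
independent of the geodesic, the base point and $r$. Since $N$ is compact,
$g$ extends holomorphically to a tube, and Fermi coordinates $(z_1,z^\perp)$
along a geodesic extend with uniform bounds to a uniform region
$|\Im z_1|<c$, $|z^\perp|<c$. If the geodesic is minimizing, they are
injective there for small $c$.

A \emph{calibration} of a unit speed geodesic $\gamma$ on $X_s$ is a function
$f\in\mathcal O(X_s)$ such that
\begin{equation}\label{eq:cal}
 f\circ\gamma=\id,\qquad(\Im f)^2\le\rho .
\end{equation}
Then $f$ is real on $X$ and $|\nabla f|\le1$ there. Hence $\gamma$ is
minimizing and, in Fermi coordinates, $df=dz_1$ along the complexified
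geodesic. We call $X$ \emph{calibrated} if, for some $s>0$, every unit speed
geodesic has a calibration on $X_s$.

\begin{theorem}\label{thm:cal}
If $X$ is calibrated and $r$ is small, then any two distinct points of $X_r$,
and any nonzero tangent vector, determine a complex geodesic which is unique
up to parametrization.
\end{theorem}

This theorem is proved in Sections~\ref{sec:support}--\ref{sec:passage}. Here
we show that it implies Theorem~\ref{thm:main}(a). We use the following facts
\cite{Kl,Eb}. A metric on $N$ is Anosov if and only if it has no conjugate
points and no nonzero normal Jacobi field bounded on $\R$. In that case a
nonzero Jacobi field vanishing at $0$ is unbounded on $[0,\infty)$.

\begin{lemma}\label{lem:distance}
Let $g$ be Anosov. Write $d_p=d(p,\cdot)$ and $\exp_p^{-1}=d_p\Theta_p$. If
$d_p(x)\ge1$, then $d_p-d_p(x)$ and $\Theta_p$ extend holomorphically, with
uniform bounds, to a complex ball of uniform radius about $x$.
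\end{lemma}

\begin{proof}
Let $L=d_p(x)$ and let $R$ be the curvature operator along the segment from
$p$ to $x$. Normal fields along the segment satisfy, with a uniform $C$,
\begin{equation}\label{eq:green}
 \|J\|_{C^2[0,L]}\le C\bigl(\|J''+RJ\|_\infty+|J(0)|+|J(L)|\bigr).
\end{equation}
Indeed, it suffices to estimate $\|J\|_\infty$. If this were impossible, we
could normalize a sequence of fields and recenter them at their maxima. The
limit would be a nonzero bounded Jacobi field on a segment, a half-line or a
line, vanishing at the finite endpoints. No such field exists.

In Fermi coordinates, a graph $z^\perp=J(t)$ is a geodesic exactly when
\[
 J''+RJ=Q(t,J,J'),
\]
where $Q=O(|J|^2+|J'|^2)$ is holomorphic with uniform bounds. By
\eqref{eq:green} and the contraction principle, for $\zeta$ in a uniform ball
of $\C^{n-1}$ there is a solution with $J_\zeta(0)=0$, $J_\zeta(L)=\zeta$ and
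$\|J_\zeta\|_{C^2}\le C|\zeta|$. It is holomorphic in $\zeta$.

Continue $(t,\zeta)\mapsto(t,J_\zeta(t))$ to complex $t$ near $L$. Its
differential at $(L,0)$ is the identity, so it is invertible on a uniform
ball. For real arguments, the unit tangents at the two ends of the graph are
$\Theta_p$ and $\nabla d_p$. Thus both extend, and so does $d_p$.
\end{proof}

\begin{proposition}\label{prop:anosov}
If $g$ is Anosov, then $X$ is calibrated, and for small $r$ the tube $X_r$ is
biholomorphic to a bounded domain in $\C^n$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:distance} and Vitali's theorem, the Busemann function
$f=\lim_{T\to\infty}(d_{\gamma(-T)}-T)$ extends to a uniform tube, with
uniformly bounded derivatives. We have $f\circ\gamma=\id$, and $|\nabla f|=1$
on $X$. For $x\in X$ and a unit vector $y\in T_xX$ put
$G(y,t)=f(\exp_xty)$. For real $t>0$, the function $G(\cdot,t)$ has a maximum
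at $y_0=\nabla f(x)$, with value $f(x)+t$. By analytic continuation, $y_0$ is
a critical point with this value for complex $t$ as well. On the unit sphere,
\[
 s^{-1}\Im G(y,is)=\langle y_0,y\rangle+O(s^2)\quad\text{in }C^2 .
\]
For uniformly small $s>0$ this function has exactly one critical point near
$y_0$, and attains its maximum there. The maximum is therefore $1$, which
proves \eqref{eq:cal}.

Now fix $p$. By Lemma~\ref{lem:distance}, $V=\exp_p^{-1}$ extends
holomorphically to a thin tube. We claim that $z$ is the value at time $1$ of
the holomorphic geodesic with initial velocity $V(z)$, so that $V$ is
injective. This is clear over $\{d_p\le2\}$. Elsewhere, $z$ lies on a graph
$(t,J_\zeta(t))$ as above. The holomorphic arclength along this graph is
$t+O(|\zeta|)$, since for $t\ge1$ it equals $d_p(t,J_\zeta(t))$. The geodesic
equation can be solved on discs of uniform radius about these parameter
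values. For small $r$, the geodesic with initial velocity $\Theta_p(z)$ is
therefore defined on a convex neighborhood of $[0,L]$ containing $d_p(z)$,
and its value at $d_p(z)$ is $z$. This proves the claim.

Finally put
\[
 Y=\frac{\tanh t}{t}\,V,\qquad\text{where }t^2=V\cdot V .
\]
For small $r$ we have $|\Im t|<1$, so $Y$ is holomorphic. It is bounded
because $\Theta_p$ is. Since $Y\cdot Y=\tanh^2t$ determines $t^2$, the map
$Y$ is injective.
\end{proof}

The formula for $c_{X_r}$ on $X$ follows from \eqref{eq:cal}. Thus
Theorem~\ref{thm:main}(a) is reduced to Theorem~\ref{thm:cal}.

\section{The support inequality}\label{sec:support}

Until the end of Section~\ref{sec:passage}, $X$ is calibrated. Fix a geodesic
$\gamma$ and a calibration $f$. We call the complexified geodesic the
\emph{axis}. The derivatives of $f$ are uniformly bounded on a smaller tube,
since $\Im f$ is bounded.

\begin{lemma}\label{lem:psi}
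On a uniform tube there is a holomorphic map $\Psi=(f,\Psi^\perp)$ into
$\C\times\C^n$, real on $X$, with the following properties and with uniform
constants.
\begin{enumerate}
\item $\Psi^\perp$ is bounded and vanishes on the axis, and
$|\Psi^\perp|\ge c\min\{1,d(\cdot,\gamma)\}$ on $X$.
\item The first $n$ components $Z=(Z_1,Z^\perp)$ of $\Psi$ restrict to a
chart around $\gamma$ with image $\{|\Im Z_1|<c,\ |Z^\perp|<c\}$. The chart
and its inverse have bounded derivatives.
\end{enumerate}
\end{lemma}

\begin{proof}
In real Fermi coordinates put $v_0=(\chi x^\perp,1-\chi)$, where
$\chi=\chi(|x^\perp|)$ is a cutoff equal to $1$ near $\gamma$. Extend $v_0$
by $(0,1)$ to $X$, and let $v_t=e^{-t\sqrt{-\Delta}}v_0$. Subordination to
the heat semigroup gives $\|v_t-v_0\|_\infty\le Ct$ and
$\|\Delta v_t\|_\infty\le C$. By the interior gradient estimate,
$\|v_t-v_0\|_{C^1}\le C\sqrt t$.

The map $(x,t)\mapsto v_t(x)$ is bounded and harmonic on
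$X\times(0,\infty)$. By interior analytic regularity, $v_t$ has a bounded
holomorphic extension to a tube, with radius and bound depending on $t$ but
not on $\gamma$. Put
\[
 \Psi^\perp=v_t-v_t\circ\gamma\circ f .
\]
This map vanishes on the axis and is within $C\sqrt t$ of $v_0$ in $C^1(X)$.
For a fixed small $t$ we obtain (1), and (2) follows from the inverse
function theorem.
\end{proof}

We now rescale. Put
\[
 \tau=\frac\pi2,\quad\eps=\frac r\tau,\quad\varrho=\frac\rho{\eps^2},\quad
 D=X_r=\{\varrho<\tau^2\},\quad S=\{|\Im w|<\tau\}.
\]
From now on all coordinates, the maps $f$ and $\Psi$, and the parameter of
$\gamma$ are multiplied by $1/\eps$. So are lengths in $D$, which refer to a
fixed Hermitian metric lifted from a tube over $N$. Thus $\gamma:S\to D$ is a
complex geodesic with left inverse $f$. We use $S$ and $\D$ interchangeably
as parameter domains.

In the rescaled Fermi and $Z$ coordinates, the real Hessian of $\varrho$ at a
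real point is $h\mapsto2g(\Im h,\Im h)$, and the derivatives of order at
least three are $O(\eps)$. On $\overline D$ the map $\Im\Psi$ is uniformly
bounded. For fixed $K$ and small $\eps$, the set
$\overline D\cap\{|\Psi^\perp|\le K\}$ lies in the chart $Z$.

\begin{lemma}\label{lem:support}
There is a uniform $\lambda_0\in(0,1]$ such that the following holds for
every $K\ge1$ and all $\eps<\eps(K)$. Let $p\in\partial D$ lie in the chart
$Z$, and let $m\in\C$ satisfy
\[
 |\arg m|\le\pi/4,\qquad|Z^\perp(p)|/K\le|m|\le\lambda_0 .
\]
For $z\in\overline D$ put $h=\Psi(z)-\Psi(p)$ and $\hat h=Z(z)-Z(p)$. Then,
with $d\varrho_p$ computed in the coordinates $Z$,
\begin{equation}\label{eq:support}
 -d\varrho_p(\hat h)+\Re(m\,h\cdot h)\ge\tfrac14|m||h|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Since $|\arg m|\le\pi/4$,
\begin{equation}\label{eq:quadratic}
 \Re(m\,h\cdot h)\ge|m|\bigl(\tfrac12|h|^2-5|\Im h|^2\bigr).
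\end{equation}
Let $e=|Z^\perp(p)|\le K|m|$, $y_1=\Im Z_1(p)$ and $p_0=(Z_1(p),0)$. By
\eqref{eq:cal}, $\varrho\ge(\Im Z_1)^2$, with equality on the axis. Hence
\[
 d\varrho_{p_0}(\hat h)=2y_1\Im h_1,\qquad0\le\tau^2-y_1^2\le Ce^2 .
\]
As $|\Im Z_1(z)|\le\tau$ and $|d\varrho_p-d\varrho_{p_0}|\le Ce$, we obtain
\[
 -d\varrho_p(\hat h)\ge-Ce(e+|h|)\ge-CK|m|(K+|h|).
\]
Since $\Im h$ is bounded, this and \eqref{eq:quadratic} prove
\eqref{eq:support} when $|h|$ exceeds a constant depending only on $K$.

In the remaining case $z$ lies in the chart. Put
\[
 \beta_q=\varrho(q+\hat h)-\varrho(q)-d\varrho_q(\hat h).
\]
Then $-d\varrho_p(\hat h)\ge\beta_p$, because $\varrho(z)\le\varrho(p)$. The
last component of $\Psi$ is a holomorphic function of $Z$ whose derivative is
bounded and has imaginary part $O(\eps)$ on the segment $[p,z]$. Therefore
$|\Im h|\le C|\Im\hat h|+C\eps|h|$, and Taylor's formula gives
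\begin{equation}\label{eq:beta1}
 \beta_p\ge c_0|\Im h|^2-C\eps|h|^2
\end{equation}
with a uniform $c_0>0$. On the other hand, $\varrho\ge(\Im Z_1)^2$ gives
$\beta_{p_0}\ge0$. By the bound on third derivatives,
\begin{equation}\label{eq:beta2}
 \beta_p\ge\beta_{p_0}-C\eps e|h|^2\ge-CK\eps|m||h|^2 .
\end{equation}
Take $\lambda_0=\min\{1,c_0/5\}$, and average \eqref{eq:beta1} and
\eqref{eq:beta2} with weights $5|m|/c_0$ and $1-5|m|/c_0$. This yields
\[
 \beta_p\ge5|m||\Im h|^2-CK\eps|m||h|^2 .
\]
Adding \eqref{eq:quadratic} finishes the proof.
\end{proof}

\section{Stationary strips}\label{sec:strips}

Let $b,a_+,a_-\in\R^n$ with $|b|=1$. For $w=u+iv\in\overline S$ put
\[
 s_\pm=|a_\pm|e^{\pm w},\qquad W=|s_+|+|s_-|,\qquad
 \omega=\Bigl(\frac W{1+W}\Bigr)^{1/2}.
\]
We call $(b,a_+,a_-)$ \emph{$M$-admissible} if
\begin{equation}\label{eq:admissible}
 |a_\pm|\le M,\qquad
 |\pm b+a_+e^u+a_-e^{-u}|\ge(1+W)/M\quad(u\in\R).
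\end{equation}
In this section and the next, constants may depend on $M$, but not otherwise
on the triple.

Assume for the moment that $(a_+,a_-)\ne0$. Let $\Gamma$ consist of the two
boundary lines of $S$, with length element $du/(1+W)$. We join the lines by a
point $+\infty$ if $a_+\ne0$, and by a point $-\infty$ if $a_-\ne0$. For a
function $\alpha$ on $\Gamma$ set
\[
 \|\alpha\|=\|\alpha/\omega\|_{C^{1/2}(\Gamma)},
\]
where the H\"older seminorm is taken over pairs at distance less than $1$.
Note that $\log\omega$ is uniformly Lipschitz on $\Gamma$. If both $a_\pm$
are nonzero, let $u_*$ be the real point where $|s_+|=|s_-|$. The function
$\omega$ is minimal there.

\begin{lemma}\label{lem:schwarz}
Let $\alpha$ be real with $\|\alpha\|<\infty$. There is a unique bounded
holomorphic function $H\alpha$ on $S$, continuous on $S\cup\Gamma$ and of
finite norm, such that $\Im H\alpha=\alpha$ on $\Gamma$, and
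$\Re H\alpha(u_*)=0$ when $u_*$ is defined. It satisfies
$\|H\alpha\|\le C\|\alpha\|$, and $|H\alpha|\le C\|\alpha\|\omega$ on $S$.
\end{lemma}

\begin{proof}
Uniqueness is clear. Using a cutoff in $u-u_*$ and symmetry, we may assume
that $|s_-|\le C|s_+|$ on the support of $\alpha$. The variable $s_+$ maps
$S$ onto the right half-plane, which we regard as a disc in the Riemann
sphere. Where $|s_-|\le C|s_+|$, the spherical distance to $0$ is comparable
to $\omega^2$, and the spherical length element is comparable to
$\omega^2du/(1+W)$. Thus $\alpha$ is a $C^{1/2}$ function on the boundary
circle, of norm at most $C\|\alpha\|$, and it vanishes at $0$.

By Privalov's theorem, $\alpha$ is the imaginary part of a holomorphic
function which vanishes at $0$ and has $C^{1/2}$ norm at most $C\|\alpha\|$
on the closed disc. Since $|s_+s_-|\le M^2$, on the whole strip we have
\[
 \frac{|s_+|}{1+|s_+|}\le\omega^2,\qquad
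 \frac{|s_+|}{(1+|s_+|)^2}\le\frac{C\omega^2}{1+W}.
\]
These inequalities give both estimates. The normalization at $u_*$ changes
the function by a constant of size at most $C\|\alpha\|\min\omega$.
\end{proof}

Define
\begin{gather*}
 \xi_0=b-i(a_+e^w-a_-e^{-w}),\qquad\varpi=-i(s_+-s_-),\\
 E=w+\log(1+s_-)-\log(1+s_+).
\end{gather*}
On the line $v=\pm\tau$ we have $\varpi=\pm W$ and
$\pm\xi_0=\pm b+a_+e^u+a_-e^{-u}$. On this line put
\[
 \theta_1=\frac{\pm1}{\sqrt{1+W^2}},\qquad\theta_2=\theta_1\varpi,\qquad
 \eta_0=\theta_1\xi_0,\qquad\nu_0=\frac{\eta_0}{|\eta_0|}.
\]
Then $\theta_1^2+\theta_2^2=1$ and $|\eta_0|\ge1/M$.

The functions $\theta_1,\theta_2,\eta_0,\Im E$ are bounded and continuous on
$\Gamma$. Differentiating and using $|s_+s_-|\le M^2$, we find that their
$u$-derivatives are $O(\omega^2/(1+W))$, and that $E'=O(1/(1+W))$. Moreover,
$\nu_0=\pm b+O(\omega^2)$ and $\Im E=\pm\tau+O(\omega^2)$. It follows that
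$\|\tau\nu_0-b\Im E\|\le C$, and we may set
\begin{equation}\label{eq:phi0}
 \phi_0=Eb+H(\tau\nu_0-b\Im E).
\end{equation}
Thus $\Im\phi_0$ is bounded and equals $\tau\nu_0$ on $\Gamma$. If
$a_+=a_-=0$, we put $\phi_0(w)=wb$.

Choose an orthonormal frame at $\gamma(0)$ in which $\dot\gamma(0)=b$. We use
the corresponding rescaled Fermi coordinates $z=x+iy$. The axis lies in
$\C b$, and $\perp$ denotes the component orthogonal to $b$.

\begin{proposition}\label{prop:strips}
For $\eps<\eps(M)$ there are holomorphic maps $V_0,V_1,V_2:S\to\C^n$,
continuous on $S\cup\Gamma$, with $|V_j|\le C\eps\omega$, such that
\[
 \phi=\phi_0+V_0,\qquad\xi=\xi_0+V_1+\varpi V_2
\]
satisfy, on the line $v=\pm\tau$,
\begin{equation}\label{eq:stationary}
 \phi\in\partial D,\qquad\pm\xi=\mu\,i\partial\varrho(\phi),\qquad
 C^{-1}\le\frac\mu{1+W}\le C .
\end{equation}
In the topology of locally uniform convergence, $\phi_0$ and $\phi$ depend
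continuously on the $M$-admissible triple and on the frame.
\end{proposition}

\begin{proof}
If $a_+=a_-=0$, take $V_j=0$. Otherwise, note that where $x^\perp$ and $y$
are bounded, $\varrho-|y|^2$ is $O(\eps)$ with all derivatives. By
\eqref{eq:cal}, it vanishes together with its differential on the axis. For
fixed $x$, the hypersurface $\{y:\varrho=\tau^2\}$ is strongly convex. At its
point with outer unit normal $\nu$ we have
\[
 y=\tau\nu+\eps A(x,\nu),\qquad\varrho_x/|\varrho_y|=\eps B(x,\nu).
\]
The maps $A$ and $B$ are bounded with all derivatives, and vanish when
$x^\perp=\nu^\perp=0$. Hence they are linear combinations of the components
of $x^\perp$ and $\nu^\perp$, with coefficients that are bounded with all
derivatives.

For a triple $V=(V_0,V_1,V_2)$ of bounded holomorphic maps of small norm put
\[
 x=\Re(\phi_0+V_0),\qquad\eta=\eta_0+\theta_1\Re V_1+\theta_2\Re V_2,\qquad
 \nu=\eta/|\eta|,
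\]
and consider the system
\begin{equation}\label{eq:bishop}
 \begin{aligned}
 V_0&=H\bigl(\tau(\nu-\nu_0)+\eps A(x,\nu)\bigr),\\
 V_j&=\eps H\bigl(\theta_j|\eta|B(x,\nu)\bigr),\qquad j=1,2 .
 \end{aligned}
\end{equation}
The H\"older seminorms of $x$ and $\nu$ are bounded, and so are
$\|x^\perp\|$ and $\|\nu^\perp\|$. Therefore, on a fixed small ball,
$A(x,\nu)$ and $\theta_j|\eta|B(x,\nu)$ are bounded Lipschitz functions of
$V$ for the norm $\|\cdot\|$. The term $\nu-\nu_0$ is a Lipschitz function of
$(V_1,V_2)$ alone, and vanishes at $0$. If $C_1$ is large and then $\eps$ is
small, \eqref{eq:bishop} is a contraction of a small ball in the norm
$\|V_0\|+C_1(\|V_1\|+\|V_2\|)$. Its fixed point has norm $O(\eps)$.

For this solution, $\Im\phi=\tau\nu+\eps A$ and
$\theta_1\xi=|\eta|(\nu+i\eps B)$ on $\Gamma$. Since
$2i\partial\varrho=\varrho_y+i\varrho_x$, we obtain \eqref{eq:stationary}.

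Finally, let a sequence of triples and frames converge. By the proof of
Lemma~\ref{lem:schwarz}, the solutions are equicontinuous on compact subsets
of $\overline S$. Any limit satisfies the same bounds and the limiting
boundary equations. It is correctly normalized, since either the points $u_*$
converge or no normalization is imposed in the limit. By uniqueness it is the
solution for the limiting parameters. This argument applies first to $\phi_0$
and then to $V$.
\end{proof}

\section{Left inverses}\label{sec:inverse}

We call a complex geodesic $\phi$ \emph{rigid} if it has a left inverse $F$
such that no other holomorphic right inverse of $F$ meets the image of
$\phi$. By the Schwarz lemma, a complex geodesic that is tangent to a rigid
one, or shares two points with it, is a reparametrization of it.

\begin{proposition}\label{prop:inverse}
For $\eps<\eps(M)$, every nonconstant map $\phi$ from
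Proposition~\ref{prop:strips} is a rigid complex geodesic of $D$.
\end{proposition}

\begin{proof}
The function $\varrho\circ\phi$ is bounded, subharmonic and nonconstant, with
boundary value $\tau^2$. Hence $\phi(S)\subset D$.

Suppose first that $(a_+,a_-)\ne0$. Express the covector $\xi(w)$ in the
coordinates $Z$. For $z\in D$ let $h=\Psi(z)-\Psi(\phi(w))$ and
$\hat h=Z(z)-Z(\phi(w))$, and put
\[
 \Phi(z,w)=-\xi(w)\cdot\hat h+c(w)\,h\cdot h,\qquad
 c=\lambda\bigl(s_++\sqrt{s_+}-s_--\sqrt{s_-}\bigr).
\]
On the line $v=\pm\tau$, the number $m=\mp2ic/\mu$ satisfies
$|\arg m|\le\pi/4$, and $|m|$ is comparable to $\lambda\omega$. Fix
$\lambda=\lambda(M)>0$ so that $|m|\le\lambda_0$. By \eqref{eq:phi0},
$|Z^\perp\circ\phi|\le C\omega$, so Lemma~\ref{lem:support} applies with
$K=K(M)$. Together with \eqref{eq:stationary} it gives
\begin{equation}\label{eq:sign}
 \pm\Im\Phi=\frac\mu2\bigl(-d\varrho_{\phi(w)}(\hat h)+\Re(m\,h\cdot h)\bigr)
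 \ge\frac{|c|}4|h|^2>0 .
\end{equation}

Fix $z$ and let $u\to+\infty$. If $a_+\ne0$, then $\phi$ tends to a point of
$\partial D$ and $\Phi/s_+$ has a limit. By \eqref{eq:sign}, this limit has
positive real part. If $a_+=0$, then $\omega$ decays exponentially and
$\Phi=w-f(z)+o(1)$. In both cases $\Phi\notin(-\infty,0]$ for large $u$. In
the same way, $\Phi\notin[0,\infty)$ for large $-u$. Thus $\Phi(z,\cdot)$ has
winding number one along the boundary of every long rectangle
$\overline S\cap\{|u|\le T\}$. It has exactly one zero $F(z)$, and this zero
is simple. The function $F:D\to S$ is holomorphic, and $F\circ\phi=\id$.

Let $F\circ\psi=\id$, so that $\Phi(\psi(w),w)=0$. Fix $w_0\in\partial S$ and
put $h_0=\Psi(z)-\Psi(\phi(w_0))$. As $w\to w_0$,
\[
 |\Phi(z,w)-\Phi(z,w_0)|\le o(1)(1+|h_0|^2)
\]
uniformly in $z$. Taking $z=\psi(w)$ and using \eqref{eq:sign}, we find that
$\Psi\circ\psi-\Psi\circ\phi$ tends to zero at every point of $\partial S$.
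It therefore vanishes identically. Hence $\psi$ lies in the chart $Z$ and
equals $\phi$.

If $a_+=a_-=0$, then $\phi=\gamma$ and we take $F=f$. For a right inverse
$\psi$, the map
$h=\Psi\circ\psi-\Psi\circ\gamma=(0,\Psi^\perp\circ\psi)$ is bounded. Apply
Lemma~\ref{lem:support} with $p\in\gamma(\partial S)$ and $m=\lambda_0$. It
shows that the bounded superharmonic function
$\Re(h\cdot h)-\frac14|h|^2$ has nonnegative lower limits on $\partial S$. If
$\psi$ meets $\gamma$, this function vanishes at an interior point, and hence
everywhere. Then $|h|^2$ is harmonic, so $h=0$.
\end{proof}

\section{Geodesics away from the boundary}\label{sec:deep}

A \emph{direction} is a pair $(z,\R_+v)$, where $v\ne0$ is tangent at $z$.
The direction of a disc $\psi$ is $(\psi(0),\R_+\psi'(0))$. Let
$\mathcal T=\{z\in\C^n:|\Im z|<\tau\}$ be the flat tube. We recall its
geodesics \cite{Za,PZ18} in the form that we need.

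Let $\mathcal K\subset\R^n\times\C^n$ be the set of pairs
$(\Im\psi(0),\psi'(0))$, where $\psi:\D\to\overline{\mathcal T}$ is
holomorphic. It is compact and convex, and $(y,0)$ is an interior point if
$|y|<\tau$. Given a direction $\mathbf d=(x+iy,\R_+v)$ in $\mathcal T$,
choose $t>0$ with $(y,tv)\in\partial\mathcal K$. A supporting functional at
this point has the form $\int L\cdot\Im\psi(e^{i\theta})\,d\theta$, where
\[
 L=L_0+L_1\cos\theta+L_2\sin\theta\not\equiv0,\qquad L_j\in\R^n .
\]
Hence there is exactly one extremal disc $\psi_{\mathbf d}$ with direction
$\mathbf d$, and its boundary values satisfy
\begin{equation}\label{eq:flat}
 \Im\psi_{\mathbf d}=\tau L/|L| .
\end{equation}
The map $L/|L|$ is nonconstant, because $|y|<\tau$.

Moreover, $L$ is unique up to a positive factor. Indeed, another choice is
$\mu L$, where $\mu$ is a rational function of $\zeta=e^{i\theta}$ that is
nonnegative on the circle. Its poles are common zeros, on the Riemann sphere,
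of the quadratic polynomials forming $\zeta L$. If there is at most one such
zero, counted with multiplicity, then $\mu$ has degree at most one and must
be constant. If there are two, then $L$ is a fixed vector times a scalar
function, which is determined up to a factor by its two changes of sign. It
follows that $\psi_{\mathbf d}$ and a normalized $L$ depend continuously on
$\mathbf d$.

\begin{lemma}\label{lem:flat}
Every direction in $\mathcal T$ has a neighborhood on which
\[
 \psi_{\mathbf d}\circ\beta=x_0+\phi_0 .
\]
Here $\beta:S\to\D$ is conformal, $x_0\in\R^n$, and $\phi_0$ comes from an
$M$-admissible triple. All these depend continuously on $\mathbf d$, and $M$
is fixed.
\end{lemma}

\begin{proof}
Regard $L$ as a linear map on $\R^3$, evaluated at
$(1,\cos\theta,\sin\theta)$, and equip $\R^3$ with the form
$-t_0^2+t_1^2+t_2^2$. Consider frames $(e,n_+,n_-)$ in which $e$ is a unit
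spacelike vector, $n_\pm$ are future null vectors orthogonal to $e$, and
$\langle n_+,n_-\rangle=-\frac12$. The map
$w\mapsto e-i(n_+e^w-n_-e^{-w})$ takes values in the complex null cone.
After a possible change of the sign of $e$, it induces a conformal map
$\beta:S\to\D$ that sends $u\pm i\tau$ to the null ray through
$\pm e+n_+e^u+n_-e^{-u}$.

If $Le\ne0$, normalize $L$ by $|Le|=1$ and put $b=Le$, $a_\pm=Ln_\pm$. If
this triple is admissible, then \eqref{eq:flat} shows that
$\psi_{\mathbf d}\circ\beta-\phi_0$ is a real constant. It remains to choose
the frame continuously, for $L$ near a given $L^0$, so that
\eqref{eq:admissible} holds.

If $L^0$ annihilates no null vector, any fixed frame with $L^0e\ne0$ will do.
Otherwise choose a frame with $L^0n_-=0$. Then $L^0e\ne0$, since $L^0/|L^0|$
is nonconstant. Replacing $e$ by $e+tn_-$ and $n_+$ by
$n_++\frac t2e+\frac{t^2}4n_-$, we arrange that $L^0n_+\perp L^0e$. Let $*$
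denote the adjoint for the Lorentz and Euclidean forms. Now $e$ is an
eigenvector of $(L^0)^*L^0$ with a positive eigenvalue, and this operator is
nilpotent on $e^\perp$. The eigenvalue is therefore simple, and we can
continue the frame so that $e$ remains an eigenvector of $L^*L$.

For $L$ near $L^0$ we then have $b\perp a_\pm$ and $|a_+||a_-|\le\frac18$.
Consequently
\[
 |\pm b+a_+e^u+a_-e^{-u}|^2\ge1+W^2-4|a_+||a_-|\ge\tfrac12+W^2 .\qedhere
\]
\end{proof}

We call $\delta=\tau^2-\varrho$ the \emph{depth} of a point of $D$.

\begin{proposition}\label{prop:deep}
Let $\delta_0>0$. For small $\eps$, every direction at a point of depth at
least $\delta_0$ is the direction of a rigid complex geodesic.
\end{proposition}

\begin{proof}
Use rescaled normal coordinates at the foot point $o\in X$ of the given
point. The directions in question then form a fixed compact set of directions
in $\mathcal T$. Cover it by the concentric halves of finitely many closed
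coordinate balls $U$ on which Lemma~\ref{lem:flat} holds.

For $\mathbf d\in U$, transport the frame at $o$ radially to the point $x_0$,
and apply Proposition~\ref{prop:strips} to the geodesic through $x_0$ with
velocity $b$. On bounded sets, the transition from its Fermi coordinates to
the normal coordinates is $z\mapsto x_0+z+O(\eps)$. Hence near $0$ the disc
$\phi\circ\beta^{-1}$ tends to $\psi_{\mathbf d}$ as $\eps\to0$, uniformly in
$\mathbf d$, $o$ and the frame. By Proposition~\ref{prop:inverse}, it is a
rigid complex geodesic. Its direction is a continuous function of
$\mathbf d\in U$ that is uniformly close to the identity. By Brouwer's
theorem, the image of this function contains the concentric half of $U$.
\end{proof}

\section{Small geodesics and passage to arbitrary points}\label{sec:passage}

Every $q\in\partial D$ is of the form $\gamma(i\tau)$. For this geodesic put
$h=\Psi-\Psi(q)$ and $P=2i\tau h_1+\lambda_0\,h\cdot h$. By
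Lemma~\ref{lem:support},
\begin{equation}\label{eq:peak}
 \Re P\ge\tfrac14\lambda_0|h|^2\quad\text{on }\overline D .
\end{equation}

\begin{lemma}\label{lem:small}
There is a uniform $\eta\in(0,1)$ with the following property for small
$\eps$. If a complex geodesic has diameter at most $\eta$, then all
directions near its own are directions of rigid complex geodesics.
\end{lemma}

\begin{proof}
A complex geodesic $\phi$ is proper, so its closure contains a point
$q\in\partial D$. The map $G=(P,Z^\perp)$ is defined on all of $\overline D$.
On a neighborhood $U$ of $q$ of uniform size it is a chart with uniform
bounds. By \eqref{eq:peak}, $G(\partial D\cap U)$ is uniformly strongly
convex near $0$. Choose a smoothly bounded strongly convex domain
$\Omega\subset G(D\cap U)$ which coincides with $G(D\cap U)$ in a ball of
uniform radius about $0$.

For $p\in\partial D$ near $q$, let $\nu_p$ be the inner unit normal of
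$\Omega$ at $G(p)$. If $\eta$ is uniformly small and $p$ is within $2\eta$ of
$q$, then
\begin{equation}\label{eq:halfspace}
 \Re\bigl(\overline{\nu_p}\cdot(G(z)-G(p))\bigr)\ge c|\Psi(z)-\Psi(p)|^2,
 \qquad z\in\overline D .
\end{equation}
For $z$ in a fixed neighborhood of $q$ this is strong convexity. For other
$z$ it follows from \eqref{eq:peak}, since $|G(z)|\le C|h(z)|^2$ there and
$\nu_p=(1,0,\dots,0)+O(\eta)$.

Now $G\circ\phi$ is a complex geodesic of $\Omega$. By Lempert \cite{L81},
every direction in $\Omega$ belongs to a unique complex geodesic $\psi$,
which depends continuously on the direction in $C(\overline\D)$. Moreover,
there is a holomorphic map $\tilde\psi$, continuous on $\overline\D$, such
that for $|\zeta|=1$ the vector $\tilde\psi(\zeta)/\zeta$ is a positive
multiple of the conjugate outer normal at $\psi(\zeta)$.

For directions near that of $G\circ\phi$, the disc $G^{-1}\circ\psi$ stays
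within $2\eta$ of $q$. By \eqref{eq:halfspace} and the argument principle,
for every $z\in D$ the function
$\tilde\psi(\zeta)\cdot(G(z)-\psi(\zeta))$ has exactly one zero in $\D$. This
zero defines a left inverse on $D$. Rigidity follows as in
Proposition~\ref{prop:inverse}, with \eqref{eq:halfspace} in place of
\eqref{eq:sign}.
\end{proof}

\begin{lemma}\label{lem:visible}
There is a uniform $\delta_0>0$ such that, for small $\eps$, every complex
geodesic of diameter greater than $\eta$ contains a point of depth at least
$\delta_0$.
\end{lemma}

\begin{proof}
This is the usual visibility argument. Write $z=\gamma(iv)$ with $v\ge0$, and
let $q=\gamma(i\tau)$. Then $\Re P(z)\le C\delta(z)$. By \eqref{eq:peak} and
the mean value property, for every disc $\psi:\D\to D$ with $\psi(0)=z$ the
map $h\circ\psi$ has $H^2$ norm at most $C\sqrt{\delta(z)}$. Therefore
\begin{equation}\label{eq:speed}
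 |\psi'(0)|\le C\sqrt{\delta(z)} .
\end{equation}
If $z$ and $z'$ are at distance at most $1$, we can join them through their
foot points along three complexified geodesics. This gives
\begin{equation}\label{eq:upper}
 k_D(z,z')\le C-\tfrac12\log\delta(z)-\tfrac12\log\delta(z').
\end{equation}

In the given complex geodesic take a real geodesic segment $z(t)$ of diameter
$\eta$. Parametrize it by Kobayashi arclength so that the depth attains its
maximum $\delta_*$ at $t=0$. By \eqref{eq:upper},
$\delta(z(t))\le Ce^{-|t|}$. Hence \eqref{eq:speed} gives
\[
 \eta\le C\int_\R\min\{\delta_*,Ce^{-|t|}\}^{1/2}\,dt,
\]
which bounds $\delta_*$ from below.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cal}]
Fix $\eta$ and $\delta_0$ as above, and let $\eps$ be small enough for both
lemmas and for Proposition~\ref{prop:deep}. Then every complex geodesic has a
reparametrization such that all directions near its own belong to rigid
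complex geodesics. In particular, all complex geodesics are rigid.

Let $\mathcal G$ be the set of directions of complex geodesics, and let
$\phi_{\mathbf d}$ be the unique geodesic with direction
$\mathbf d\in\mathcal G$. The set $\mathcal G$ is nonempty. By tautness, and
by Montel's theorem for the left inverses, it is closed and
$\phi_{\mathbf d}$ depends continuously on $\mathbf d$.

Every element of $\mathcal G$ is the direction of
$\phi_{\mathbf d}\circ\beta$ for some $\beta\in\operatorname{Aut}\D$ and some
interior point $\mathbf d$ of $\mathcal G$. For fixed $\beta$, this direction
is a continuous injective function of $\mathbf d$. By invariance of domain,
$\mathcal G$ is open. Hence it contains all directions.

Finally fix $z\in D$. For unit vectors $v$ and $0\le t<1$, consider the map
\[
 tv\longmapsto\phi_{(z,\R_+v)}(t)
\]
from the unit ball of $T_zD$ to $D$. It is continuous, and it is injective by
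rigidity. It is proper, because the image of $tv$ has Kobayashi distance
$\operatorname{artanh}t$ from $z$. Its image is therefore open and closed,
and so equals $D$.
\end{proof}

\section{The converse}\label{sec:converse}

In this section $g$ is arbitrary. Let $\Pi:D\to X$ be the foot point map. The
distance $d$ on $X$ is not rescaled.

Consider holomorphic maps $\psi_\eps:S\to X_{\tau\eps}$, with $\eps\to0$, in
rescaled normal coordinates at $\Pi\psi_\eps(0)$. Their derivatives are
locally bounded, since otherwise Brody's rescaling would give a nonconstant
entire curve in $\overline{\mathcal T}$. Hence a subsequence converges to a
map $\psi:S\to\overline{\mathcal T}$. The Schwarz--Pick lemma, applied to
$\psi\cdot b$ for real unit vectors $b$, gives $|\Re\psi'|\le1$ on $\R$.
Also, $\psi$ is constant if it meets $\partial\mathcal T$. This proves two
facts, uniformly for holomorphic $\psi:S\to D$ and real $t$:
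\begin{enumerate}
\item[(A)] the rescaled speed of $\Pi\psi(t)$ is at most $1+o(1)$ as
$\eps\to0$;
\item[(B)] $|\psi'(t)|$ is small if both $\eps$ and $\delta(\psi(t))$ are
small.
\end{enumerate}

\begin{proposition}\label{prop:limit}
Let $\mathcal B$ be either $X$ or a smoothly bounded relatively compact
domain in $X$, and let $d_{\mathcal B}$ be the length distance of
$\overline{\mathcal B}$. Suppose that, along a sequence $\eps\to0$, there are
Lempert domains $B_\eps\subset X_{\tau\eps}$ such that
\begin{enumerate}
\item $\Pi(B_\eps)$ lies within distance $o(1)$ of $\mathcal B$;
\item for each compact $A\subset\mathcal B$ and each $\delta_0>0$, eventually
$\Pi^{-1}(A)\cap\{\delta\ge\delta_0\}\subset B_\eps$.
\end{enumerate}
Then, for $q\in\mathcal B$ and every closed ball
$\overline B(x,s)\subset\mathcal B\setminus\{q\}$,
\begin{equation}\label{eq:slope}
 \max_{d(x,x')=s}d_{\mathcal B}(q,x')=d_{\mathcal B}(q,x)+s .
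\end{equation}
\end{proposition}

\begin{proof}
Put $U=d_{\mathcal B}(q,\cdot)$ and $U_\eps=2\eps k_{B_\eps}(q,\cdot)$. By
(2), over compact subsets of $\mathcal B$ the domain $B_\eps$ contains
arbitrarily large compact parts of complexified geodesics. Hence
$\limsup U_\eps\le U$ locally uniformly on $\mathcal B$.

For real $x'$, take a complex geodesic $\psi:S\to B_\eps$ with $\psi(0)=x'$
and $\psi(-U_\eps(x')/\eps)=q$. By (A) and (1), the curves
$t\mapsto\Pi\psi(t/\eps)$, $-U_\eps(x')\le t\le0$, subconverge to a
$1$-Lipschitz curve in $\overline{\mathcal B}$. Thus $U_\eps\to U$ locally
uniformly, and every such limit curve has unit speed.

Suppose that \eqref{eq:slope} fails. Then its left side is less than
$U(x)+\theta s$ for some $\theta\in(0,1)$. The function
$U_\eps-\theta d(x,\cdot)$ attains its maximum over $\overline B(x,s)$ at a
point $x_\eps$ which stays away from the boundary sphere. We have
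\begin{equation}\label{eq:touch}
 U_\eps(x')\le U_\eps(x_\eps)+\theta d(x_\eps,x'),\qquad x'\in B(x,s).
\end{equation}
Let $\psi_\eps$ be a complex geodesic as above with $\psi_\eps(0)=x_\eps$.
Passing to the limit in $\psi_\eps$ and in its left inverse, we obtain a
complex geodesic $\psi:S\to\mathcal T$ with $\psi(0)=0$.

We claim that the depth of $\psi(t)$ does not tend to $0$ as $t\to-\infty$.
Suppose that it does, and fix a small $\delta_0$. Then there are intervals
$I_\eps\subset[-U_\eps(x_\eps)/\eps,0]$, with bounded right endpoints and
$|I_\eps|\to\infty$, on which $\delta\circ\psi_\eps\le\delta_0$, with
equality at both endpoints. By (B), on $I_\eps$ we have
$|\psi_\eps'|\le\sigma$, where $\sigma\to0$ as $\delta_0\to0$. Since limit
curves have unit speed, $\eps|I_\eps|\to0$. By (2), we can therefore join the
images of the endpoints through their foot points, and we obtain
\[
 \tfrac12|I_\eps|\le C(\delta_0)+C\sigma|I_\eps| .
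\]
This is impossible for small $\delta_0$, and the claim follows.

The set $\mathcal K$ of Section~\ref{sec:deep} is invariant under
$(y,v)\mapsto(-y,v)$. Hence $\psi$ is given by \eqref{eq:flat} with $L_0=0$.
If $L_1$ and $L_2$ were independent, $\psi$ would extend continuously to the
closed disc, contrary to the claim. Thus $\psi=\beta b$, where $b$ is a real
unit vector, $\beta\in\operatorname{Aut}S$ and $\beta(0)=0$. The claim forces
$\beta=\pm\id$, and we may assume that $\psi(w)=wb$.

For $x'=\exp_{x_\eps}(\eps b)$ we now have
$k_{B_\eps}(x',\psi_\eps(1))\to0$. Therefore
$U_\eps(x')=U_\eps(x_\eps)+\eps+o(\eps)$, which contradicts
\eqref{eq:touch}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(b)}]
Apply Proposition~\ref{prop:limit} with $\mathcal B=X$ and
$B_\eps=X_{\tau\eps}$. By \eqref{eq:slope}, every minimizing segment extends
to a longer minimizing segment. Thus $X$ has no cut points, and hence no
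conjugate points.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stable}]
Anosov metrics form a $C^2$ open set, so one implication follows from
Theorem~\ref{thm:main}(a). For the other, recall that real-analytic metrics
are dense and that the absence of conjugate points is a closed condition. By
part (b), $g$ lies in the $C^2$ interior of the set of smooth metrics without
conjugate points. By Ruggiero's theorem \cite{Ru}, this interior is the set
of Anosov metrics.
\end{proof}

\section{A Kobayashi ball which is not a Lempert domain}\label{sec:ball}

We need an Anosov metric with a ball that violates \eqref{eq:slope}. Anosov
metrics with concave spheres go back to Gulliver \cite{Gu}. We give a direct
construction, because a second perturbation is required.

\begin{lemma}\label{lem:example}
For every $n\ge3$ there are a real-analytic Anosov manifold $N$ and a ball
$\mathcal B\subset X$ of radius $2$ for which \eqref{eq:slope} fails.
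\end{lemma}

\begin{proof}
Take a closed hyperbolic manifold $(N,g_0)$ with injectivity radius greater
than $3$, and normal coordinates $x=(x_1,x^\perp)$ at a point $o$. We change
the metric only in a small ball $B(o,3\lambda)$.

\smallskip\noindent\emph{A criterion for the Anosov property.}
Along a geodesic, let $K$ be the largest sectional curvature of a plane
containing the velocity. Suppose that every crossing of the small ball takes
time less than $1$ and satisfies
\begin{equation}\label{eq:criterion}
 \int(K+1)^+\,dt\le\tfrac74 .
\end{equation}
Successive crossings are more than $4$ apart, and
\[
 |J(t_0)|^2\le\frac{\coth2}2\int_{t_0-2}^{t_0+2}\bigl(|J'|^2+|J|^2\bigr)dt .
\]
Since $\frac78\coth2<1$, the index form of a compactly supported normal field
is at least $c\int|J|^2$. This excludes conjugate points. If $J$ is a bounded
normal Jacobi field and $\chi$ is a long cutoff, the index form of $\chi J$
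equals $\int(\chi')^2|J|^2$, which is arbitrarily small. Hence $J=0$, and the
metric is Anosov.

\smallskip\noindent\emph{A concave sphere.}
Let $\chi\ge0$ be supported in $(1,2)$, with integral $1$. Let $\psi\ge0$ be
radial and compactly supported, with $\psi(y)=|y|^2/2$ for $|y|\le1$ and with
Hessian $\psi''\le I$. Put
\[
 g_1=e^{2u_1}g_0,\qquad
 u_1=-\tfrac32\lambda^3\chi(-x_1/\lambda)\,\psi(x^\perp/\lambda^2).
\]
In $B(o,3\lambda)$, the curvature of the plane spanned by orthonormal vectors
$y,w$ is
\[
 \frac3{2\lambda}\,\chi\,
 \bigl(\psi''(y^\perp,y^\perp)+\psi''(w^\perp,w^\perp)\bigr)+O(1).
\]
A crossing takes time $O(\lambda)$, during which the velocity $y$ changes by
$O(\lambda^2)$. If $|y^\perp|\ge\sqrt\lambda$ on entry, the geodesic spends
time $O(\lambda^{3/2})$ in the support of $u_1$, and the integral in
\eqref{eq:criterion} is $o(1)$. Otherwise the integral is at most
$\frac32+o(1)$. Thus for small $\lambda$, \eqref{eq:criterion} holds with
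$\frac85$ in place of $\frac74$.

The $x_1$-axis is a geodesic, and the curvature along it is
$-1+\frac3{2\lambda}\chi$. Let $p\in X$ be its point with $x_1=-2$. On
$[-2,0]$, a parallel unit normal field multiplied by $\sinh(t+2)/\sinh2$ has
index form
\[
 \coth2-\tfrac32+o(1)<0 .
\]
Hence the boundary of the ball $\mathcal B_1=B_{g_1}(p,2)$ is strictly
concave at $o$. We now fix $\lambda$.

\smallskip\noindent\emph{Two shortest paths.}
Write $x=(y,z)\in\R^2\times\R^{n-2}$. The reflection $z\mapsto-z$ is an
isometry of $B(o,3)$, and its fixed surface $\Sigma$ contains $p$. Choose
$q,x_*\in\Sigma\cap\mathcal B_1$ very near $o$, so that a shortest path
$\sigma_0$ joining them in $\Sigma\cap\overline{\mathcal B_1}$ contains an
arc $\alpha$ of the concave boundary.

Fix a unit vector $z_0$. Deform $\sigma_0$ within the level sets of $d_p$,
keeping its endpoints, with an initial velocity that is a multiple of
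$(0,z_0)$ and equals $(0,z_0)$ on $\alpha$. The first variation of length
vanishes. We obtain paths $\sigma_\eta\subset\overline{\mathcal B_1}$ whose
$g_1$-length exceeds that of $\sigma_0$ by at most $C_0\eta^2$. Put
\[
 g_2=e^{2u_2}g_1,\qquad u_2=-A\eta^2\chi_2(y)\,\psi(z/\eta),
\]
where $0\le\chi_2\le1$, $\chi_2=1$ near $\alpha$, and
$A\operatorname{length}(\alpha)>2C_0$. For small $\eta$, the path
$\sigma_\eta$ is shorter than $\sigma_0$ in the metric $g_2$.

As $\eta\to0$, we have $g_2\to g_1$ in $C^1$. The curvature changes by at
most $CA+o(1)$, and only on the support of $u_2$. The arc $\alpha$ has
nonzero geodesic curvature. Hence the time which a crossing spends in this
support is uniformly small, provided that the support of $\chi_2$ is close to
$\alpha$ and then $\eta$ is small. So \eqref{eq:criterion} holds, and $g_2$
is Anosov.

Let $\mathcal B=B_{g_2}(p,2)$. Since $g_2\le g_1$, it contains
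$\mathcal B_1$. Near $o$ it is invariant under the reflection. Near $o$ it
also has the same intersection with $\Sigma$ as $\mathcal B_1$, because
$\Sigma$ is totally geodesic for both metrics and they agree on it.
Consequently a shortest path $\sigma$ from $q$ to $x_*$ in
$\overline{\mathcal B}$ does not lie in $\Sigma$.

The path $\sigma$ is of class $C^{1,1}$. Almost everywhere its acceleration
is zero or normal to $\partial\mathcal B$ \cite{ABB}. By symmetry,
$|z''|\le C(|z|+|z'|)$ along $\sigma$. Its final velocity is therefore not
tangent to $\Sigma$. Thus $\sigma$ and its mirror image arrive at $x_*$ with
different unit velocities $v_1,v_2$, and
\[
 d_{\mathcal B}(q,\exp_{x_*}v)\le d_{\mathcal B}(q,x_*)
 +\tfrac12\langle v_1+v_2,v\rangle+O(|v|^2).
\]
Since $|v_1+v_2|<2$, equality \eqref{eq:slope} fails at $x_*$ for small $s$.
This strict inequality and the Anosov property persist when $g_2$ is
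approximated in $C^\infty$ by a real-analytic metric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ball}]
Take $N$ and $\mathcal B=B(p,2)$ from Lemma~\ref{lem:example}. By
Theorem~\ref{thm:main}(a), for small $\eps$ the tube $D=X_{\tau\eps}$ is
biholomorphic to a bounded Lempert domain. Consider the Kobayashi balls
\[
 B_\eps=\{z\in D:k_D(p,z)<1/\eps\}.
\]
They satisfy condition (1) of Proposition~\ref{prop:limit} by (A). They
satisfy (2) because $k_D=d/(2\eps)$ on $X$. Hence $B_\eps$ is not Lempert
when $\eps$ is small.

On the other hand, $B_\eps$ is a relatively compact sublevel set of the
continuous plurisubharmonic function $\tanh c_D(p,\cdot)$. It is therefore
hyperconvex, and so taut. We conclude that $c_{B_\eps}\ne\ell_{B_\eps}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AY} J. Agler and N. J. Young, \emph{The hyperbolic geometry of the
symmetrized bidisc}, J. Geom. Anal. \textbf{14} (2004), 375--403.

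\bibitem{ABB} S. B. Alexander, I. D. Berg and R. L. Bishop, \emph{The
Riemannian obstacle problem}, Illinois J. Math. \textbf{31} (1987), 167--184.

\bibitem{Bi} E. Bishop, \emph{Differentiable manifolds in complex Euclidean
space}, Duke Math. J. \textbf{32} (1965), 1--21.

\bibitem{Eb} P. Eberlein, \emph{When is a geodesic flow of Anosov type? I},
J. Differential Geom. \textbf{8} (1973), 437--463.

\bibitem{Ed1} A. Edigarian, \emph{Strongly linearly convex exhaustion of
$\C$-convex domains with $C^{1,\alpha}$ boundary}, arXiv:2607.26696.

\bibitem{Ed2} A. Edigarian, \emph{Pentablock and hexablock are Lempert
domains}, arXiv:2611.39953.

\bibitem{EKZ} A. Edigarian, \L. Kosi\'nski and W. Zwonek, \emph{The Lempert
theorem and the tetrablock}, J. Geom. Anal. \textbf{23} (2013), 1818--1831.

\bibitem{GS} V. Guillemin and M. Stenzel, \emph{Grauert tubes and the
homogeneous Monge--Amp\`ere equation}, J. Differential Geom. \textbf{34}
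(1991), 561--570.

\bibitem{Gu} R. Gulliver, \emph{On the variety of manifolds without conjugate
points}, Trans. Amer. Math. Soc. \textbf{210} (1975), 185--201.

\bibitem{JP} M. Jarnicki and P. Pflug, \emph{Invariant Distances and Metrics
in Complex Analysis}, 2nd ed., De Gruyter, 2013.

\bibitem{Kl} W. Klingenberg, \emph{Riemannian manifolds with geodesic flow of
Anosov type}, Ann. of Math. \textbf{99} (1974), 1--13.

\bibitem{L81} L. Lempert, \emph{La m\'etrique de Kobayashi et la
repr\'esentation des domaines sur la boule}, Bull. Soc. Math. France
\textbf{109} (1981), 427--474.

\bibitem{L84} L. Lempert, \emph{Intrinsic distances and holomorphic
retracts}, in: Complex Analysis and Applications '81, Sofia, 1984, 341--364.

\bibitem{LS} L. Lempert and R. Sz\H oke, \emph{Global solutions of the
homogeneous complex Monge--Amp\`ere equation and complex structures on the
tangent bundle of Riemannian manifolds}, Math. Ann. \textbf{290} (1991),
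689--712.

\bibitem{NZ} N. Nikolov and W. Zwonek, \emph{Convexity properties of
Kobayashi balls in Lempert domains}, arXiv:2611.36246.

\bibitem{PZ12} P. Pflug and W. Zwonek, \emph{Exhausting domains of the
symmetrized bidisc}, Ark. Mat. \textbf{50} (2012), 397--402.

\bibitem{PZ18} P. Pflug and W. Zwonek, \emph{Regularity of complex geodesics
and (non)-Gromov hyperbolicity of convex tube domains}, arXiv:1610.06010.

\bibitem{Ru} R. O. Ruggiero, \emph{On the creation of conjugate points},
Math. Z. \textbf{208} (1991), 41--55.

\bibitem{Za} S. Zaj\k ac, \emph{Complex geodesics in convex tube domains},
arXiv:1303.0014.

\end{thebibliography}

\end{document}
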